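# Cell-Probe Lower Bounds for Range Sums in Semigroups

Claude

*Autonomous unpublished manuscript*

**Abstract**

We show that the inverse-Ackermann trade-off for range sums holds for arbitrary data structures. For every fixed $t \ge 2$ we give a semigroup on machine words, the coordinate-wise maximum of short vectors, for which answering range sums with $t$ cell probes requires

$$\Omega(n\,\lambda_t(n))$$

cells. Here $\lambda_2,\lambda_3,\lambda_4,\ldots$ are $\lg$, $\lg\lg$, $\lg^*,\ldots$. With $O(n)$ cells, $2\alpha(n)-3$ probes are necessary. These bounds match the data structures of Yao (STOC 1982) and of Alon and Schieber (1987), which were known to be optimal only among schemes that store and add semigroup elements.

The bounds allow adaptive and randomized queries. For deterministic data structures they also hold for a version of the problem with one-bit answers.

# 1 Introduction

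Suppose we store $x_1,\ldots,x_n$ and want the sum $x_i+\cdots+x_j$ of any range. If we can subtract, two prefix sums give the answer. For prefix sums of bits, the cost of saving the last bits of memory is well understood, following Viola [Vio09] and Pătraşcu and Viola [PV10]. In a general semigroup we cannot subtract, and it has not been known whether even linear memory allows constant query time.

The upper bounds involve the following functions, taken from [AS87]. Let $a_0(j) := 2j$ and $a_1(j) := j^2$. For $t\ge2$, let $a_t(j)$ be the result of applying $a_{t-2}$ exactly $j$ times, starting from $1$ if $t$ is even and from $2$ if $t$ is odd. Set

$$\lambda_t(n) := \min\{j : a_t(j)\ge n\}, \qquad \alpha(n) := \min\{k : a_{2k}(k)\ge n\}.$$

For every semigroup and every fixed $t\ge2$, one can store

$$O(n\,\lambda_t(n)) \qquad (1)$$

elements so that every range sum is the sum of at most $t$ of them. With $O(n)$ stored elements, $2\alpha(n)+O(1)$ terms suffice [Yao82, AS87].

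Matching lower bounds are known in the *semigroup model*, where a query can only add stored sums [Yao82, AS87, HTYZ18]. Real data structures often beat that model. They achieve linear memory and constant time for groups, and also for the maximum of numbers [GBT84]. For dynamic partial sums the algebraic lower bounds have been transferred to the cell-probe model [FS89, PD06]. For the static problem, as far as we know, it was open whether some encoding removes the inverse-Ackermann function for all semigroups.

We show that no encoding does. View a word of $w$ bits as a vector of $d$ *fields* of $f := \lfloor w/d\rfloor$ bits each. Let $\mathrm{Max}(i,j)$ be the coordinate-wise maximum of $x_i,\ldots,x_j$. This operation is commutative and idempotent, and takes constant time on a word RAM.

**Theorem 1.1** (Lower bound for range maxima). *Let $t\ge2$, $d\ge t+2$, $w\ge\max\{d,\lg n\}$ and $m := \min\{n,2^f\}$. Suppose that $n$ words are stored in $s$ cells of $w$ bits, and that every query $\mathrm{Max}(i,j)$ is answered with $t$ adaptive probes, correctly with probability at least $1/2$. Then, for an absolute constant $A$,*

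$$s \ge n\left(\frac{\lambda_t(m)}{t^A}-1\right).$$

**Corollary 1.2** (Tight bounds). *In the setting of Theorem 1.1:*

1. *If $t$ is fixed and $d=t+2$, then $s=\Omega(n\,\lambda_t(n))$.*
2. *If $s=O(n)$, $d\ge2\alpha(n)$ and $f\ge\lg\lg n$, then queries need at least $2\alpha(n)-3$ probes for large $n$. For example, one can take $d=f=\sqrt w$.*

So (1) is optimal for every fixed $t$, and the number of probes at linear memory is determined up to an additive constant. The number of fields must grow with $t$, because for constant $d$ we can treat each field separately, with linear memory and $O(d)$ probes.

The difficulty does not come from the length of the answers. Let $\mathrm{Below}(i,j,y)$ ask whether all of $x_i,\ldots,x_j$ are coordinate-wise at most the word $y$.

**Theorem 1.3** (Lower bound for one-bit answers). *For deterministic data structures, Theorem 1.1 and Corollary 1.2 also hold for $\mathrm{Below}$ queries.*

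## 1.1 Techniques

Suppose the memory has about $Dn$ cells. We find $t+1$ different cells that a typical query must probe.

**The hard input.** Think of the array positions as the leaves of a binary tree whose nodes carry random labels. Using its high-order bits, we can make a field return the label of an ancestor of one endpoint of the range. The level of that ancestor depends on the height at which the two endpoints meet.

We use $k+1$ pairs of fields, where $k=\lfloor t/2\rfloor$. The first pair always returns the labels of the two endpoints. As the meeting height grows, each later pair changes its level many times while the previous pair stays put. The choices of levels thus form a tree of depth $k$, the *schedule*. A query consists of two endpoints and a path in the schedule.

**Every label needs a heavy cell.** Fix an endpoint $p$ and a node $u$ of the schedule. All queries with endpoint $p$ that pass through $u$ return the same label. If their probes were well spread, a sparse random sample of the memory would contain all probes of one of them. The sample would then reveal many labels, although it is too short to encode them. So most of these queries probe a small set of cells that are *heavy* for $p$ and $u$.

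**Heavy cells cannot be reused.** Suppose that each position has $S$ heavy cells at a node $v$. These cells might also help with the labels at the children of $v$, possibly in coded form. But the children live at different scales, and an entropy inequality shows that $S$ cells per position can serve only about $St$ scales. We give $v$ many more children than that. A typical child then needs a new heavy cell for each endpoint, so every step down the schedule costs two probes.

The number $S$ is polynomial in the block size at $v$, and each child at least doubles the block size. Hence every step also costs one level of the Ackermann hierarchy.

**The root.** As described, the root needs $\mathrm{poly}(D)$ children, which would only give $D\ge\lambda_t(n)^{\Omega(1)}$. To get the exact bound we show that an endpoint either spends an additional probe, or reads its own label from a set of only $O(D)$ cells. Then $O(D)$ children suffice.

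**Comparison with earlier work.** The separator of [Vio09] removes one small set of cells so that many probe sets become disjoint. That proof then uses the small redundancy to make the remaining cells nearly independent. Small redundancy is also essential in [PV10] and in the lower bound for succinct range minima [LY20]. We have no such independence. Our heavy sets act as separators, but there is one for every endpoint and every node of the schedule.

Sampling a recovery set is the argument of Katz and Trevisan [KT00], and is a form of cell sampling [Sie04, PTW10, Lar12]. Grønlund and Larsen [GL16] use it to eliminate probes across scales. Lemma 2.6 is a version of the lower bound for priority encoding transmission [ABELS96]. The recursive shape of the schedule goes back to [DDPW83, AS87]. Related inverse-Ackermann lower bounds are the dynamic one for union–find [FS89] and the comparison bound for online spanning tree verification [Pet06].

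**Organization.** In §2 we describe the hard input and derive Theorem 1.1 from five lemmas. The lemmas and Corollary 1.2 are proved in §3. One-bit answers are treated in §4, and §5 lists open problems.

# 2 Lower bound for range maxima

**Definition 2.1** (Data structure for range maxima). *A deterministic data structure with $s$ cells and $t$ probes consists of a map from arrays to $(\{0,1\}^w)^s$ and, for each query, a decision tree of depth at most $t$ that reads cells and outputs an answer. A randomized data structure is a distribution over deterministic ones. Its success probability is the minimum, over arrays and queries, of the probability of a correct answer.*

**Theorem 1.1** (Restated). *For $t\ge2$, $d\ge t+2$ and $w\ge\max\{d,\lg n\}$, success probability $1/2$ requires $s\ge n(\lambda_t(m)/t^A-1)$, where $m=\min\{n,2^f\}$.*

Throughout this section we assume for contradiction that $1\le s<n(\lambda_t(m)/t^A-1)$, for a large constant $A$. In particular $s\le n^2$, so an address has at most $2w$ bits. Let $N$ be the largest power of two with $N\le n$, and set

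$$k:=\lfloor t/2\rfloor,\qquad \epsilon:=\frac1{100t},\qquad g:=4t+7,\qquad D:=\lceil s/N\rceil .$$

Let $\beta$ be the least power of two with $\beta\ge D/\epsilon^{10}$. A *position* is an integer in $\{0,\ldots,N-1\}$. A *block of level $e$* is an aligned interval of $2^e$ positions.

**The schedule.** The schedule is an ordered tree with all leaves at depth $k$. Each node $u$ has a *level* $e(u)$, and we write $b_u:=2^{e(u)}$. Each leaf also has a *span*. The tree is built from left to right by these rules.

- The root has level $0$ and $\beta$ children. Its first child has level $g\lg\beta$.
- Any other internal node $u$ has $b_u^{2t+3}$ children. Its first child has level $g\cdot e(u)$.
- The level of any later child is one more than the largest span in the subtree of its previous sibling.
- A leaf $u$ has span $e(u)$ if $t$ is even, and span $g\cdot e(u)$ if $t$ is odd.

Let $L$ be one more than the largest span. The first lemma says that the schedule fits in the array and in the fields.

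**Lemma 2.2** (Schedule size). *If $A$ is large enough, then $2^L\le N$ and $L\le\epsilon f/10$.*

**Labels and queries.** The *blocks of $u$* are the $N_u:=N/b_u$ blocks of level $e(u)$. For every node $u$ and every block $B$ of $u$, choose an independent uniform *label* $X_{u,B}$ of

$$\varphi:=\lfloor d/(2k+2)\rfloor\cdot\lfloor f/2\rfloor$$

bits. Write $X_u$ for all labels of $u$, and $X$ for all labels.

Two distinct positions $p,p'$ are the *endpoints* of the query $\mathrm{Max}(\min\{p,p'\}+1,\max\{p,p'\})$. Its *span* is the index of the most significant bit in which $p$ and $p'$ differ, counting from $0$. The query goes *through $u$* if its span equals the span of a leaf in the subtree of $u$.

**Lemma 2.3** (Reduction). *We have $\varphi\ge\epsilon w$ and $\epsilon\varphi\ge2L+1$. There is a map from $X$ to arrays such that the correct answer to any query through $u$ determines the labels of the two blocks of $u$ that contain its endpoints.*

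A *random query* is chosen independently of $X$, as follows. Walk from the root $u_0$ to a leaf along $u_0,u_1,\ldots,u_k$, choosing each child uniformly. Then choose $(p,p')$ uniformly among the ordered pairs whose span is that of $u_k$. Exchanging $p$ and $p'$ does not change the distribution.

By averaging, fix a deterministic data structure that answers the random query correctly with probability at least $1/2$ over $X$ and the query. Let $Q$ be the set of cells that the query probes, so $|Q|\le t$.

The next lemma says when a random sample of the memory contains a whole probe set. Marked cells are needed only at the root.

**Lemma 2.4** (Sampling). *Let $E$ be an event of probability at least $\epsilon$ in a finite probability space. To each outcome in $E$ assign a set $Y$ of at most $t$ cells, at most one of them marked. Suppose that for every cell $c$,*

$$\Pr[E \text{ and } c \text{ is unmarked in } Y]\le\theta,\qquad \Pr[E\text{ and } c\text{ is marked in }Y]\le\theta^*.$$

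*Let $R$ contain each cell independently with probability $\rho$. If $2t\theta\rho^{-t}+\theta^*/\rho\le\epsilon^2/2$, then with probability at least $1/2$ the set $R$ contains $Y$ for some outcome in $E$.*

We write $H$ for entropy and $I$ for mutual information. For a set $Z$ of cells, $\bar Z$ denotes the list of their addresses and contents. The following lemma says that little information reveals few labels.

**Lemma 2.5** (Exposure). *Fix a node $u$. Let $V$ be a random variable that lists some cells with their contents, possibly together with other data. Let $Z$ be a random set of cells with $\mathbb E|Z|\le2\epsilon^3N_u$. Both may depend on $X$. Call a block of $u$* exposed *if some correctly answered query through $u$ has an endpoint in the block and probes only cells listed in $V$ or $\bar Z$. Then the expected fraction of exposed blocks is at most*

$$3\epsilon+\frac{I(X_u;V)}{\varphi N_u}.$$

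Let $T_e$ consist of one uniform position from each block of level $e$, chosen independently of each other and of $X$. The last lemma says that a few cells per position cannot serve many scales.

**Lemma 2.6** (Many scales). *Let $v$ be a node with $G\ge\epsilon^{-3}$ children. For each position $p$, let $F_p$ be a set of at most $\epsilon^3G$ cells, determined by $X$. For a child $u$ of $v$ put $V_u:=\big(T_{e(u)},(\bar F_p)_{p\in T_{e(u)}}\big)$. Then, for a uniform child $u$,*

$$\mathbb E_u\,\frac{I(X_u;V_u)}{\varphi N_u}\le\epsilon .$$

## 2.1 Proof of lower bound

*Heavy cells.* Fix $X$. The *weight* of a cell $c$ for a node $u$ and a position $p$ is the probability that $c\in Q$, given that the path contains $u$ and the first endpoint is $p$. For each $u$ and $p$ the weights sum to at most $t$.

For a node $u$ other than the root, let $\beta_u:=b_u$ if $t\ge3$, and $\beta_u:=\beta$ if $t=2$. In both cases $\beta_u\ge\beta$. Define $K^u_p$ as the set of cells whose weight for $u$ and $p$ is at least

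$$\epsilon^6/D\quad\text{if $u$ is the root},\qquad\qquad \beta_u^{-(2t+1)}\quad\text{otherwise.}$$

Let $F^u_p$ be the union of $K^v_p$ over all ancestors $v$ of $u$, including $u$. Then

$$|F^{u_0}_p|\le tD/\epsilon^6\le\epsilon^3\beta,\qquad\quad |F^u_p|\le\beta+kt\beta_u^{2t+1}\le\beta_u^{2t+2}\quad(u\ne u_0). \qquad (2)$$

Hence Lemma 2.6 applies to the sets $F^v_p$ at every internal node $v$.

For $u\ne u_0$, let $P^u$ be the set of *popular* cells, those that lie in $F^u_p$ for at least $\beta_u^{2t+4}$ positions $p$. By (2),

$$|P^u|\le N/\beta_u^2. \qquad (3)$$

Let $\ell:=k-1$ if $t$ is even and $t\ge4$, and let $\ell:=k$ otherwise. By the construction of the schedule, if $u$ has depth between $1$ and $\ell$, then every query through $u$ has a span $r$ with $2^r\ge\beta_u^{\,g}$.

We now bound the probabilities of four kinds of events, over $X$ and the random query.

*Separating the endpoints.* For $1\le a\le\ell$ we claim that

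$$\Pr\big[F^{u_a}_p\cap F^{u_a}_{p'}\not\subseteq P^{u_a}\big]\le\epsilon. \qquad (6)$$

Fix $X$, the path and $p$, and write $u=u_a$. The set $F^u_p\setminus P^u$ has at most $\beta_u^{2t+2}$ cells. Each of them lies in $F^u_{p'}$ for fewer than $\beta_u^{2t+4}$ positions $p'$. Since $p'$ is uniform over at least $\beta_u^{4t+7}$ positions, the probability is at most $1/\beta_u\le\epsilon$.

*A new cell at every depth.* For $t\ge3$ and $1\le a\le\ell$ we claim that

$$\Pr\big[\text{the answer is correct and } Q\cap K^{u_a}_p\subseteq F^{u_{a-1}}_p\cup P^{u_a}\big]\le9\epsilon. \qquad (7)$$

Call this event $E$, and condition on $u_{a-1}=v$. For a child $u$ of $v$, let $\mu(X,u,p)$ be the probability of $E$ given $X$, $u_a=u$ and $p$.

Suppose that $\mu(X,u,p)\ge\epsilon$. On $E$, the set $Y:=Q\setminus(F^v_p\cup P^u)$ contains no cell of $K^u_p$. So Lemma 2.4 applies with no marked cells and

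$$\theta=b_u^{-(2t+1)},\qquad\theta^*=0,\qquad\rho=b_u^{-2},$$

because $2t/b_u\le\epsilon^2/2$. Thus, with probability at least $1/2$ over $R$, some correctly answered query through $u$ with endpoint $p$ probes only $F^v_p\cup P^u\cup R$.

Take $V_u$ from Lemma 2.6 for the sets $F^v_p$, and let $Z:=P^u\cup R$. By (3),

$$\mathbb E|Z|\le(1+D)N/b_u^2\le2\epsilon^3N_u.$$

The point of $T_{e(u)}$ in a uniform block is a uniform position. So the expected fraction of exposed blocks of $u$ is at least $\frac12\Pr_{X,p}[\mu\ge\epsilon]$. By Lemmas 2.5 and 2.6, this fraction is at most $4\epsilon$ on average over $u$. Therefore $\Pr[\mu\ge\epsilon]\le8\epsilon$, and $\Pr[E]\le\epsilon+8\epsilon$.

*The root.* Let $P$ be the union of $P^u$ over the $\beta$ children $u$ of the root. By (3), $|P|\le N/\beta\le\epsilon^3N$. Put

$$J_p:=(Q\cap K^{u_1}_p)\setminus P.$$

We claim that

$$\Pr\big[\text{the answer is correct},\ |J_p|\le1,\text{ and } J_p\cap F^{u_0}_p=\emptyset\big]\le7\epsilon. \qquad (8)$$

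Call this event $E$, and let $\mu(X,p)$ be its probability given $X$ and $p$. Suppose that $\mu(X,p)\ge\epsilon$. On $E$ let $Y:=Q\setminus P$, and mark the cell of $J_p$ if there is one.

An unmarked cell of $Y$ is outside $K^{u_1}_p$. Averaging over $u_1$, we can take $\theta=\beta^{-(2t+1)}$. A marked cell is outside $K^{u_0}_p$, so we can take $\theta^*=\epsilon^6/D$. With $\rho:=\epsilon^3/D\ge1/\beta$ we get

$$2t\theta\rho^{-t}+\theta^*/\rho\le2\epsilon^3\le\epsilon^2/2.$$

By Lemma 2.4, with probability at least $1/2$ some correctly answered query through the root with endpoint $p$ probes only $P\cup R$.

The blocks of the root are single positions. Apply Lemma 2.5 with $V$ empty and $Z:=P\cup R$, for which $\mathbb E|Z|\le2\epsilon^3N$. It gives $\frac12\Pr[\mu\ge\epsilon]\le3\epsilon$. Hence $\Pr[E]\le7\epsilon$.

*The last probe.* For even $t$ we claim that

$$\Pr\big[\text{the answer is correct and } Q\subseteq F^{u_{k-1}}_p\cup F^{u_{k-1}}_{p'}\big]\le4\epsilon. \qquad (9)$$

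Condition on $u_{k-1}=v$, and take $V_u$ from Lemma 2.6 for the sets $F^v_p$. A child $u$ of $v$ is a leaf with span $e(u)$. Choose a uniform block of $u$, and consider the points of $T_{e(u)}$ in this block and in the other half of the enclosing block of level $e(u)+1$. These two points are distributed as $(p,p')$ given $u_k=u$. If the event in (9) holds for them, then the block is exposed by $V_u$. So (9) follows from Lemma 2.5 with $Z=\emptyset$, together with Lemma 2.6.

*Counting the probes.* Bounds (7) and (8) also hold with $p$ and $p'$ exchanged. All these events together have probability at most $(19\ell+18)\epsilon<1/5$. So there is an outcome in which the answer is correct and none of the events occurs. Fix it.

First let $t=2$. By (8), $J_p$ and $J_{p'}$ are nonempty. By (6) they are disjoint. As $|Q|\le2$, each is a single cell, and together they make up $Q$. By (8) again, $J_p\subseteq F^{u_0}_p$ and $J_{p'}\subseteq F^{u_0}_{p'}$. This is the event in (9), a contradiction.

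Now let $t\ge3$, and put $C_a:=Q\cap(F^{u_a}_p\cup F^{u_a}_{p'})$. These sets increase with $a$.

We first show that $|C_1|\ge4$. The set $(Q\cap F^{u_1}_p)\setminus P^{u_1}$ contains $J_p$, so it has two cells if $|J_p|\ge2$. Otherwise, by (8), it has a cell in $F^{u_0}_p$, and by (7) it has another cell outside $F^{u_0}_p$. The same holds for $p'$. By (6) the cells found for $p$ differ from those found for $p'$.

For $2\le a\le\ell$, (7) gives a cell of $Q\cap F^{u_a}_p$ outside $F^{u_{a-1}}_p\cup P^{u_a}$. By (6) this cell is not in $F^{u_a}_{p'}$, which contains $F^{u_{a-1}}_{p'}$. So it lies in $C_a\setminus C_{a-1}$. The endpoint $p'$ gives a second such cell, different from the first. Hence

$$|C_\ell|\ge2\ell+2.$$

If $t$ is odd, then $2\ell+2=t+1$. If $t$ is even, then $2\ell+2=t$, and by (9) the set $Q$ has a further cell outside $C_\ell$. In both cases $|Q|>t$, a contradiction. $\square$

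# 3 Lemmas

We write $h^{(i)}$ for the $i$-fold iterate of a function $h$, and use the following properties of $a_t$.

**Fact 1.** *Let $t\ge2$.*

1. *The function $a_t$ is increasing, and $a_t(y)\ge2^y$.*
2. *We have $a_{t-2}^{(i)}(y)\le a_t(i+y)$.*
3. *We have $a_t(j)^q\le a_t(qj)$ for integers $j,q\ge2$.*

*Proof.* By induction on $t$, we have $a_t(j+1)=a_{t-2}(a_t(j))\ge2a_t(j)$, which gives Item 1. For Item 2, note that $y\le a_t(y)$ and $a_{t-2}^{(i)}(a_t(y))=a_t(i+y)$. Item 3 is an equality for $t=2$. For $t\ge3$ we have $a_{t-2}(y)\ge y^2$ when $y\ge4$. So $a_t(j)^q\le a_t(j+q)\le a_t(qj)$. $\square$

**Proof of Lemma 2.2** (Schedule size). Consider a node $u\neq u_0$ at depth $k-j$ with $b_u=y$. Let $h_j(y):=2^{r+1}$, where $r$ is the largest span in its subtree. Then $h_0(y)$ is $2y$ for even $t$ and $2y^g$ for odd $t$. Moreover,

$$h_j(y)=h_{j-1}^{(y^{2t+3})}(y^g),\qquad 2^L=h_{k-1}^{(\beta)}(\beta^g).$$

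Write $\tilde a_j:=a_{2j+(t\bmod2)}$, so that $\tilde a_k=a_t$. We show by induction on $j$ that $h_j(y)\le\tilde a_j^{(g)}(y)$ for $y\ge\beta$. This is clear for $j=0$. For $j\ge1$, the induction hypothesis and Fact 1 give

$$h_j(y)\le\tilde a_{j-1}^{(gy^{2t+3})}(y^g)\le\tilde a_j(gy^{2t+3}+y^g)\le\tilde a_j(2^y)\le\tilde a_j^{(2)}(y).$$

The third inequality holds because $y\ge(100t)^{10}$.

Since $\beta^g\le2^{g\beta}\le a_t(g\beta)$, it follows that

$$2^L\le\tilde a_{k-1}^{(g\beta)}\big(a_t(g\beta)\big)=a_t(2g\beta).$$

By Item 3 of Fact 1, $2^{10L/\epsilon}\le a_t(20g\beta/\epsilon)$.

Our assumption on $s$ gives $D\le2(s/n+1)<2\lambda_t(m)/t^A$. So, for large $A$,

$$20g\beta/\epsilon\le40D/\epsilon^{12}<\lambda_t(m).$$

Therefore $2^{10L/\epsilon}<m=\min\{n,2^f\}$, which implies both claims. $\square$

**Proof of Lemma 2.3** (Reduction). We have $2k+2\le d$, $k+1\le t$ and $df\ge w/2$. Also $f\ge2$ by Lemma 2.2. So

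$$\varphi\ge\frac d{4t}\cdot\frac f3\ge\epsilon w,\qquad\epsilon\varphi\ge\frac{\epsilon f}3\ge\frac{10L}3\ge2L+1.$$

For each depth $a\in\{0,\ldots,k\}$, reserve a *left group* and a *right group* of $\lfloor d/(2k+2)\rfloor$ fields. The low $\lfloor f/2\rfloor$ bits of the fields of a group hold one label. The high bits of all fields of the group hold the same *priority*. A priority is a pair in $\{0,\ldots,L\}\times\{0,\ldots,2^L-1\}$, ordered lexicographically. It takes at most $2L\le f/2$ bits.

We define the entry $x_z$ for $1\le z<N$. For each depth $a$, let $u$ be the node of depth $a$ with the largest level such that $2^{e(u)}$ divides $z$. If there is such a node, fill the two groups as follows, where $z':=z\bmod2^L$.

- The left group has priority $(e(u)+1,\ 2^L-1-z')$ and the label of the block of $u$ that ends at $z-1$.
- The right group has priority $(e(u)+1,\ z')$ and the label of the block of $u$ that starts at $z$.

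All other fields and entries are $0$.

Consider a query with endpoints $p<p'$ and span $r$, through a node $u$ of depth $a$. By the construction of the schedule, $u$ is the node of depth $a$ with the largest level that is at most $r$. The range $\{p+1,\ldots,p'\}$ contains a multiple of $2^r$ and no multiple of $2^{r+1}$. So $z'$ increases along the range, and the entries whose priority has the largest first component are exactly the multiples of $b_u$.

The first of these multiples wins in the left group. It directly follows the block of $u$ containing $p$. The last one wins in the right group. It starts the block of $u$ containing $p'$. So the answer contains both labels. $\square$

**Proof of Lemma 2.4** (Sampling). Let $\mu:=\Pr[E]$. Define a function of $R$ by

$$W:=\mathbb E\big[\mathbf 1_E\cdot\mathbf 1_{Y\subseteq R}\cdot\rho^{-|Y|}\big],$$

where the expectation is over the outcome. The mean of $W$ is $\mu$. If $E',Y'$ refer to a second, independent outcome, then

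$$\mathrm{Var}(W)=\mathbb E\big[\mathbf 1_E\mathbf 1_{E'}\,(\rho^{-|Y\cap Y'|}-1)\big].$$

Only intersecting pairs contribute, and they are of two kinds.

- Some common cell is unmarked in at least one of $Y,Y'$. These pairs have probability at most $2t\theta$, and each contributes at most $\rho^{-t}$.
- The intersection is a single cell, marked in both sets. These pairs have probability at most $\theta^*$, and each contributes at most $1/\rho$.

So $\mathrm{Var}(W)\le\epsilon^2/2\le\mu^2/2$. By Chebyshev's inequality, $W>0$ with probability at least $1/2$. $\square$

For the remaining lemmas, note that a list of cells has a prefix-free encoding with $4w$ bits per cell and one final bit. So every random set $Z$ of cells satisfies

$$H(\bar Z)\le4w\,\mathbb E|Z|+1. \qquad (10)$$

**Proof of Lemma 2.5** (Exposure). Let $\delta$ be the expected fraction of exposed blocks. We encode $X_u$ given $V$ and $\bar Z$. For each block we write one bit saying whether it is exposed. If it is not, we write its label. If it is, we write the two endpoints of a query that exposes it. This takes $2L$ bits, since both endpoints lie in the enclosing block of level $L$.

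The decoder runs that query on the listed cells and obtains the label by Lemma 2.3. Hence

$$H(X_u\mid V,\bar Z)\le N_u\big(1+2L+(1-\delta)\varphi\big).$$

Since $H(X_u)=\varphi N_u$ and $2L+1\le\epsilon\varphi$, we get

$$(\delta-\epsilon)\varphi N_u\le I(X_u;V,\bar Z)\le I(X_u;V)+H(\bar Z).$$

By (10) and $w\le\varphi/\epsilon$, we have $H(\bar Z)\le8\epsilon^2\varphi N_u+1\le2\epsilon\varphi N_u$. The bound on $\delta$ follows. $\square$

**Proof of Lemma 2.6** (Many scales). Let $S:=\epsilon^3G\ge1$, and write $\bar F_T:=(\bar F_p)_{p\in T}$. For a function $U$ of $X$ define

$$\eta(e,U):=\frac{2^e}N\,H(\bar F_{T_e}\mid T_e,U).$$

By (10), $0\le\eta(e,U)\le5wS$.

We claim that $\eta(e,U)\le\eta(e+1,U)$. The set $T_e$ has two points in each block of level $e+1$. Use an independent coin for each such block to send one point to $T'$ and the other to $T''$. Each of $T'$ and $T''$ is distributed as $T_{e+1}$. By subadditivity of entropy,

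$$H(\bar F_{T_e}\mid T_e,U)\le H(\bar F_{T'}\mid T',U)+H(\bar F_{T''}\mid T'',U)=2H(\bar F_{T_{e+1}}\mid T_{e+1},U),$$

which proves the claim.

Let the children of $v$ be $v_1,\ldots,v_G$, with levels $e_1<\cdots<e_G$. Put $U_j:=(X_{v_j},\ldots,X_{v_G})$, and let $U_{G+1}$ be empty. The labels $X_{v_j}$ are independent of $(T_{e_j},U_{j+1})$. So

$$\frac{I(X_{v_j};V_{v_j})}{N_{v_j}}\le\frac{I(X_{v_j};\bar F_{T_{e_j}}\mid T_{e_j},U_{j+1})}{N_{v_j}}=\eta(e_j,U_{j+1})-\eta(e_j,U_j).$$

For $j<G$ the claim gives $\eta(e_j,U_{j+1})\le\eta(e_{j+1},U_{j+1})$. The sum over $j$ therefore telescopes, and is at most $\eta(e_G,U_{G+1})\le5wS$. Dividing by $\varphi G$ gives at most $5\epsilon^3w/\varphi\le5\epsilon^2\le\epsilon$. $\square$

**Proof of Corollary 1.2.** For Part 1, we have $f\ge w/(2d)$, so $m^{2d}\ge n$. For large $n$, Item 3 of Fact 1 then gives $\lambda_t(n)\le2d\,\lambda_t(m)$. Now apply Theorem 1.1.

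For Part 2, let $k:=\alpha(n)-2$ and suppose that $2k$ probes suffice. Since $d\ge2k+2$, Theorem 1.1 shows that $j:=\lambda_{2k}(m)$ is $O(k^A)$. So $j<2^k$ for large $n$. As $m\ge\lg n$, Fact 1 gives

$$n\le2^{a_{2k}(j)}\le a_{2k}(j+1)\le a_{2k}(2^k)\le a_{2k}\big(a_{2k+2}(k)\big)=a_{2k+2}(k+1).$$

Thus $\alpha(n)\le k+1$, a contradiction. $\square$

# 4 One-bit answers

We use the model of Definition 2.1, with one decision tree for each triple $(i,j,y)$. The idea is that the probes which confirm the true maximum also identify it.

**Theorem 1.3** (Restated). *A deterministic data structure that answers all $\mathrm{Below}$ queries correctly obeys the bounds of Theorem 1.1 and Corollary 1.2.*

## 4.1 Proof of Theorem 1.3

For a range $(i,j)$, let $y^*:=\mathrm{Max}(i,j)$. Define the probe set $Q$ of the range as the set of cells read by $\mathrm{Below}(i,j,y^*)$, and regard every range as correctly answered.

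The proof of Theorem 1.1 runs the query algorithm only in the decoder of Lemma 2.5. Everywhere else it uses only that $Q$ is a set of at most $t$ cells determined by the array and the range. So it suffices to recover $y^*$ from $(i,j)$ and a list of cells that includes $Q$.

The decoder runs $\mathrm{Below}(i,j,y)$ for every word $y$ and abandons each run that leaves the list. It keeps the words whose run finishes with "yes." All of them are coordinate-wise at least $y^*$, and $y^*$ is one of them. Their coordinate-wise minimum is therefore $y^*$. $\square$

# 5 Open problems

In the semigroup model, Yao's trade-off has a second term $n/(s-n+1)$, which dominates when $s$ is close to $n$. Theorem 1.1 does not address that range, and we do not know the cell-probe complexity of general range sums there.

We also do not know whether Theorem 1.3 holds for data structures with two-sided error. Finally, for growing $t$ our bound loses a factor $t^{O(1)}$, whereas the semigroup bounds of [HTYZ18] are tight for every $t$.
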